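\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\def\H{\mathbb{H}}
\def\Prob{{\bf P}}
\def\E{{\bf E}}
\def\eps{\varepsilon}
\def\D{{\cal D}}
\def\la{\langle}
\def\ra{\rangle}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Conformal restriction, the length of self-avoiding loops and Painlev\'e III}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the law of the natural length of the SLE$_{8/3}$ loop that winds around a cylinder: its Laplace transform is given by a Painlev\'e III transcendent. Together with a companion formula for contractible loops, this proves the continuum form of the predictions of Fendley--Saleur and Zamolodchikov for two-dimensional polymers. The proof starts from the link between conformal restriction, Ward identities and degeneracy at level two.
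\end{abstract}

\section{Introduction}

In this paper we use conformal restriction to compute the exact distribution of the length of a random fractal curve. The curve is the SLE$_{8/3}$ loop that winds around a flat cylinder, and its length $L$ is its $4/3$-dimensional Minkowski content, in units such that $\E[L]=1$. The answer (Proposition \ref{main}) is
\begin{equation}\label{FS}
\E[e^{-\lambda L}]=-3rU'(r),\qquad \lambda=\frac{9\,r^{4/3}}{4g^2},\qquad g=\frac{\Gamma(1/3)}{\Gamma(2/3)},
\end{equation}
where $U$ is the solution of the Painlev\'e III (radial sinh-Gordon) equation
\begin{equation}\label{P3}
U''+U'/r=\tfrac12\sinh 2U
\end{equation}
that vanishes at infinity and is such that $U(r)+\frac13\log r$ is bounded near $0$.

Let us first recall where this formula comes from. To weight a loop by $e^{-\lambda L}$ is to move the fugacity of a self-avoiding polygon away from its critical value. This destroys conformal invariance. Saleur \cite{Sa} noticed that the resulting field theory has a hidden $N=2$ supersymmetry. In 1992, Fendley and Saleur \cite{FS} combined this with the work of Cecotti, Fendley, Intriligator and Vafa \cite{CV,CFIV} and predicted (\ref{FS}) as the scaling function of a winding polymer. Zamolodchikov \cite{Za} then proposed a similar formula for contractible polymers, on the basis of perturbation theory and of the thermodynamic Bethe ansatz.

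At that time, neither the loop nor its length had a mathematical definition. The conjectural scaling limit of self-avoiding polygons \cite{LSW} was constructed and characterized by Werner \cite{W}. Lawler and Rezaei \cite{LR} proved that SLE has a Minkowski content, and Zhan \cite{Z1} developed the corresponding theory for loops. Much is now known about the size of this content, such as finiteness of moments \cite{RZ} and exponential integrability \cite{Z2}. Exact laws have been found for quantities defined through conformal radii, see e.g.\ \cite{ACSW}, but we know of no proof in the literature of an exact law for the length.

Our starting point is an idea of Friedrich and Werner \cite{FW}. They showed that restriction, applied to an infinitesimal slit, is a Ward identity, and that the representation it defines is degenerate at level two for SLE$_{8/3}$. Ward identities at interior points were derived from restriction in \cite{DRC}, and for loop measures in \cite{BJ,GQW}; see \cite{JSW} for an application to two-point functions. We apply the idea to the observable that records on which side of the loop a point lies. Gamsa and Cardy \cite{GC} (see also \cite{SC}) predicted that this ``twist field'' is degenerate at level two. The resulting two-point formulas in the half-plane were proved by Beliaev and Johansson Viklund \cite{BV} and by Han, Wang and Zinsmeister \cite{HWZ}.

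We will see that restriction propagates the degeneracy from two points to any number of points. This identifies the twist correlation functions with Coulomb integrals of the type introduced by Dotsenko and Fateev \cite{DF}. Merging the points in pairs gives the moments of the length. These are integrals over two species of particles of opposite charge, and exchanging the species produces (\ref{P3}). This last step is modelled on the ``topological--anti-topological'' argument of \cite{CV}, but no field theory is needed to follow it.

\section{Background}

\subsection{The measure on self-avoiding loops}

Let $\mu$ be Werner's measure on simple loops in the Riemann sphere \cite{W}. It is a multiple of the image of the Brownian loop measure of \cite{LW} under the map ``outer boundary''. It satisfies {\em conformal restriction}: a conformal map from a domain $D$ onto $D'$ sends $\mu$ restricted to loops in $D$ to $\mu$ restricted to loops in $D'$. In particular, it is M\"obius invariant. Any measure dominated by $\mu$ with this property is a multiple of $\mu$. We normalize $\mu$ so that for simply connected domains $p\in D'\subset D\subsetneq\C$,
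\begin{equation}\label{norm}
\mu(\gamma\subset D,\ \gamma\not\subset D',\ \gamma\hbox{ surrounds }p)=\log R_D(p)-\log R_{D'}(p),
\end{equation}
where $R$ is the conformal radius. The loops of diameter at least $\delta$ that meet a given bounded set have finite mass \cite{NW}, and those through a given point have mass zero.

Let $\phi_p$ map $D$ conformally onto the unit disc with $\phi_p(p)=0$, and put $h=\log|\phi_p(z)|^2$. It is proved in \cite{HWZ} that the mass of the loops in $D$ that surround both $z$ and $p$ is
$$Y(h)=-\tfrac12\big[h+(1-e^h)\,{}_3F_2(1,\tfrac43,1;\tfrac53,2;1-e^h)\big]$$
(the prefactor is matched to (\ref{norm}) by letting $z\to p$). The derivative $F$ of $x\,{}_3F_2(1,\frac43,1;\frac53,2;x)$ satisfies $\frac32x(1-x)F'+(1-2x)F=1$. Hence
\begin{equation}\label{ode}
3Y''+\coth(h/2)\,Y'=\tfrac12 .
\end{equation}

We also use the following results of \cite{Z1}. Almost every loop carries a $4/3$-dimensional Minkowski content measure $M_\gamma$, which transforms with the factor $|f'|^{4/3}$ under a conformal map $f$. Its mass in a bounded set is integrable over the loops of diameter at least $\delta$. Under $\mu(d\gamma)M_\gamma(dz)M_\gamma(dw)$, the loop given $(z,w)$ is a two-sided whole-plane SLE$_{8/3}$ through $z$ and $w$. When these points are $0$ and $\infty$, this curve, parametrized by its content, has stationary increments and is self-similar with index $3/4$.

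We view $\C^*=\C\setminus\{0\}$ as a cylinder, with the metric $|dz|/|z|$. Let $\mu_*$ be the restriction of $\mu$ to the loops that surround $0$. By scale invariance,
$$\mu_*=d\tau\otimes\Prob,\qquad \mu-\mu_*=d\tau\otimes\nu,$$
where $\tau=\log\max|\gamma|$, and $\Prob$ and $\nu$ are measures on loops modulo dilations. By (\ref{norm}), $\Prob$ is a probability measure. It is the law of the winding loop, and $\nu$ is the measure on contractible loops per unit height.

Finally, $\sigma(z)$ is $-1$ if $\gamma$ surrounds $z$ and $1$ otherwise, and $\sigma(Z)=\prod_{z\in Z}\sigma(z)$. A finite set is called even if its cardinality is.

\subsection{Coulomb integrals}

We need the following standard fact on analytic continuation. Given exponents $s_{ij}$ and a set $S$ of at least two indices, put $d(S)=|S|-1+\sum_{i<j\in S}s_{ij}$.

\begin{lemma}\label{cont}
Let $R$ be a rational function on $\C^n$ with poles only on the diagonals. Then $R\prod_{i<j}|u_i-u_j|^{2s_{ij}}$ extends from large $\Re s_{ij}$ to a meromorphic family of distributions. Its poles are at most simple and lie on the hyperplanes $d(S)\in\{0,-1,-2,\ldots\}$.
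\end{lemma}

\noindent{\bf Proof.}
In the Fulton--MacPherson blow-up \cite{FM}, the diagonals become a normal crossing divisor with one component $\{t_S=0\}$ for each $S$. Along it, $u_i-u_j$ vanishes simply if $i,j\in S$, and the Jacobian vanishes to order $|S|-2$. Our density is thus locally a smooth function times a product of factors $|t_S|^{2d(S)-2}t_S^{-m_S}$ with $m_S\in\Z$. Testing such a factor against $t_S^j\bar t_S^k$ near $0$ can only produce a simple pole at $d(S)=-k$.
\qed
\medbreak

Away from the poles, this distribution is linear in $R$, and its holomorphic derivatives are given by the usual rules, since this is so for large exponents.

To points $u_i$ with charges $e_i$ we associate
$$W=\prod_{i<j}|u_i-u_j|^{2e_ie_j/3}.$$
If $Q$ is the total charge of $S$, then
\begin{equation}\label{deg}
d(S)=Q^2/6+\sum_{i\in S}(1-e_i^2/6)-1.
\end{equation}
For charges in $\{\pm1,\pm2\}$ this is positive, except for a pair $\{2,-2\}$, where it is $-1/3$. So $W$ is a well-defined distribution, and it is locally integrable if there is no such pair. If the point $z$ has charge $1$, logarithmic differentiation gives
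\begin{equation}\label{bpz}
\Big\{\frac32\partial_z^2+\sum_{u_i\ne z}\Big(\frac{\partial_{u_i}}{u_i-z}-\frac{e_i(e_i-1)}{6(u_i-z)^2}\Big)\Big\}W=0 .
\end{equation}
For a point $y$ of charge $-2$, the corresponding term is $\partial_y(W/(y-z))$.

The symbols $X(z)$, $\bar X(w)$ and $\Phi(x)$ stand for charges $1$, $-1$ and $2$ at points of $\C^*$, and $X(Z)=\prod_{z\in Z}X(z)$. For a product ${\cal O}$ of such symbols and $a\in\{0,1\}$, we add a charge $a$ at the origin and charges $-2$ at $y_1,\ldots,y_k$, where $k$ is chosen so that the total charge is $0$ or $1$. We then put
$$\la{\cal O}\ra_a^\beta=\frac1{k!\,\omega^k}\int_{\C^k}W\prod_{l=1}^k|y_l|^\beta d^2y_l,\qquad
\omega=\int_\C\frac{d^2y}{|y(1-y)|^{4/3}}=\pi g^3 .$$
Here $\beta$ is small, and is omitted when it is zero. The bracket is $0$ if $k<0$. One should think of a charge $0$ or $1$ at infinity that brings the total to $1$. With this convention, $W\prod d^2y_l$ is M\"obius invariant when all the other charges are equal to $1$. In all cases the integral converges at infinity. We write $\Phi(\rho)$ and $\bar X(\psi)$ when the point is integrated against a test function on $\C^*$.

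\section{Ward identities and degeneracy}

For an even set $Z=\{z_1,\ldots,z_n\}\subset\C^*$, define
$$B(Z)=\mu_*(\sigma(Z)=-1).$$
This is finite. By dominated convergence, it is continuous, and it tends to $B(Z\setminus\{z_i,z_j\})$ when $z_i$ and $z_j$ merge. With $\partial_i=\partial/\partial z_i$, put
$$\D_i=\frac32\partial_i^2+\sum_{j\ne i}\frac{\partial_j}{z_j-z_i}+\frac1{z_i}\sum_j\partial_j .$$
This is the level-two operator $\frac32L_{-1}^2-L_{-2}$ at $z_i$, where the derivative in the marked point $0$ has been eliminated by translation invariance.

\begin{proposition}\label{null}
In the sense of distributions, $\D_iB=1/(4z_i^2)$ for all $i$.
\end{proposition}

The idea is that a point lies outside the loop when some path joins it to the boundary without meeting the loop, and restriction tells us what happens when the loop avoids a path.

We work in the upper half-plane $\H$, with two distinct points $z,p\in\H$. For small $\eps\in\C$, let
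$$f_\eps(w)=w+\frac{\eps}{w-z}+\frac{\bar\eps}{w-\bar z},\qquad z_\eps=z+\frac{\bar\eps}{z-\bar z},\qquad p_\eps=f_\eps(p).$$
This is the interior analogue of the slit map used in \cite{FW}. Let $A$ be a finite union of paths that end on $\R$ and avoid $z$ and $p$. Let $D$ be the component of $p$ in $\H\setminus A$, and $D_\eps$ that of $p_\eps$ in $\H\setminus f_\eps(A)$. Put
$$\Psi_D(z,p)=\mu(\gamma\subset D\hbox{ surrounds }z\hbox{ and }p)-\tfrac12\log R_D(p).$$

\begin{lemma}\label{base}
One has
$$\tfrac32\partial_z^2\Psi_D(z,p)+\partial_\eps\Psi_{D_\eps}(z_\eps,p_\eps)\big|_{\eps=0}=\Theta:=\frac1{4(p-z)^2}+\frac1{4(\bar p-z)^2}.$$
\end{lemma}

\noindent{\bf Proof.}
If $z\notin D$, then $f_\eps$ is conformal in $D$, and the left-hand side is $-\frac12\partial_\eps\log|f_\eps'(p)|=\Theta$.

Suppose that $z\in D$. The term $\bar\eps/(w-\bar z)$ is conformal in $D$, moves $z$ to $z_\eps$, and contributes $\frac14(\bar p-z)^{-2}$. The term $\eps/(w-z)$ is a Schiffer variation, which moves $\partial D$ and $p$ but not $z$. Denote its $\partial_\eps$-derivative by $\delta$, and put $l=(\phi_p'/\phi_p)(z)=\partial_zh$. The classical formulas \cite{Sch} read
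$$\delta\log R_D(p)=-\frac1{2(p-z)^2}+\frac{l^2}2,\qquad
\delta h=-\mathop{\rm Res}_{w=z}\frac{\phi_p'\phi_z'}{(w-z)\phi_p\phi_z}.$$
The constant term of $\phi_z'/\phi_z$ at $z$ is $l'/(2l)-\frac l2\coth(h/2)$, so that $\delta h=-\frac32l'+\frac12l^2\coth(h/2)$. By (\ref{ode}),
$$\tfrac32\partial_z^2Y(h)+Y'(h)\,\delta h=\tfrac12l^2\big(3Y''+\coth(h/2)Y'\big)=l^2/4 .$$
Adding $-\frac12\delta\log R_D(p)$ leaves $\frac14(p-z)^{-2}$.
\qed
\medbreak

Suppose that $A$ avoids fixed discs around $z$ and $p$. By Harnack's inequality, $\phi_p'/\phi_p$ and $\phi_z'/\phi_z$ are then bounded on a small circle around $z$, uniformly in $A$. Since $Y'$ and $Y''$ are bounded, so are the $z$-derivatives and the difference quotients in $\eps$ that occur in the lemma. We may therefore average it over $A$.

The paths have to be kept away from $z$, and we must estimate the cost of this. Let $\Delta(\zeta,r)$ denote a closed disc. Let $\Pi(\zeta,r,w)$ be the mass of the loops in $\H$ that surround $p$ but not $w$, and are such that $\gamma\cup\Delta(\zeta,r)$ separates $w$ from infinity.

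\begin{lemma}\label{pinch}
There is $\eta>0$ such that for each compact $K\subset\H$, one has $\int_K\Pi(\zeta,r,w)\,d^2\zeta=O(r^{2+\eta})$ as $r\to0$, uniformly for $p$ and $w$ bounded away from $K$.
\end{lemma}

\noindent{\bf Proof.}
We may assume that $K=\Delta(\zeta_0,r_0)$, where $\Delta(\zeta_0,4r_0)\subset\H$ contains neither $p$ nor $w$. Only Brownian loops $b$ in $\H$ that meet $\Delta(\zeta_0,2r_0)$ and leave $\Delta(\zeta_0,4r_0)$ contribute. They form a finite measure $m$. When rooted at the point farthest from $\zeta_0$, these loops are a mixture of Brownian bubbles \cite{LW}, which are $h$-processes. By Harnack's inequality, after a stopping time at which $b$ is in $\Delta(\zeta_0,2r_0)$ and until it leaves $\Delta(\zeta_0,3r_0)$, its law is within constant factors of that of Brownian motion.

Write $\Delta=\Delta(\zeta,r)$. Let $T$ be the first time $t$ at which $b[0,t]\cup\Delta$ separates $w$ from infinity, and let $T'\ge T$ be the first time at which $b[0,t]$ does. If $T<T'$, then $b_T\in\Delta$. Otherwise, choose $t<T$ with $b[t,T]\cap\Delta=\emptyset$. Neither $b[0,t]\cup\Delta$ nor $b[0,T]$ separates $w$ from infinity, and their intersection $b[0,t]$ is connected. By Janiszewski's theorem their union does not separate either, a contradiction.

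Once $b$ has closed a circuit around $\Delta$ after time $T$, it separates $w$ from infinity by itself. With probability bounded below, it does so before leaving $\Delta(\zeta,2r)$. Hence
$$\int_Km(T<T')\,d^2\zeta\le C\int_K m\big(T'<\infty,\ |b_{T'}-\zeta|\le2r\big)\,d^2\zeta\le Cr^2.$$
On the other hand, the probability that $b$ leaves $\Delta(\zeta_0,3r_0)$ without closing such a circuit is $O(r^\eta)$. So $m(T<T'=\infty)\le Cr^\eta m(T<T')$.
\qed
\medbreak

\noindent{\bf Proof of Proposition \ref{null}.}
Let $\mu_p$ be the restriction of $\mu$ to the loops in $\H$ that surround $p$. Suppose that $F$ is a bounded function of the loop that takes a constant value $F(\emptyset)$ on all small loops around $p$. Put
$$\Lambda(F)=F(\emptyset)\Psi_\H(z,p)+\frac12\int\sigma(z)\big(F(\emptyset)-F(\gamma)\big)\,d\mu_p .$$
By (\ref{norm}), $\Lambda(1_{\gamma\cap A=\emptyset})=\Psi_D(z,p)$. Let $\xi=(z,p,w_1,\ldots,w_m)$ be distinct points of $\H$, and let $F^*$ be the indicator that no $w_j$ is surrounded. We claim that
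\begin{equation}\label{claim}
\D\Lambda(F^*)=\Theta,\qquad\hbox{where }\ \D=\frac32\partial_z^2+\sum_u\frac{\partial_u}{u-z}
\end{equation}
and $u$ runs over $\bar z,p,\bar p,w_j,\bar w_j$. The first-order part of $\D$ is the derivative $\partial_\eps$ along $\xi_\eps=(z_\eps,p_\eps,f_\eps(w_1),\ldots,f_\eps(w_m))$.

Fix $\zeta$ and small $r,r'>0$, and suppose that $|z-\zeta|<r/2$. For $s\in[\frac34,3]$, let $O_s=\Delta(\zeta,sr)\cup\Delta(p,sr')$. Run $N$ independent Brownian motions from each $w_j$ until they hit $\R$. Let $I_s(\gamma)$ be the indicator that for each $j$, one of the paths from $w_j$ avoids $\gamma\cup O_s$. Its expectation $F_s(\gamma)$ is non-increasing in $s$.

By inclusion-exclusion, $I_s$ is a linear combination of functions $1_{\gamma\cap A=\emptyset}$, where the sets $A$ avoid $O_s$. The coefficients add up to $I_s(\emptyset)$. We apply Lemma \ref{base} to each term and take expectations. By conformal invariance of Brownian motion, this gives
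$$\tfrac32\partial_z^2\Lambda(F_s)+\partial_\eps\Lambda(F_s^\eps)\big|_{\eps=0}=F_s(\emptyset)\Theta .$$
Here $\Lambda(F_s^\eps)$ is defined with the points $\xi_\eps$, and with the obstacle bounded by $f_\eps(\partial O_s)$ in place of $O_s$. This obstacle lies between the sets $O_{s-\delta}$ and $O_{s+\delta}$ associated with $p_\eps$, where $\delta=C|\eps|r^{-2}$. At the points $\xi_\eps$ we therefore have
$$|\Lambda(F_s^\eps)-\Lambda(F_s)|\le\|F_{s-\delta}\|-\|F_{s+\delta}\|,$$
with the norm $\|F\|=C_{r'}|F(\emptyset)|+\int_{\gamma\not\subset\Delta(p,r'/2)}|F|\,d\mu_p$. The integral of the right-hand side over $s\in[1,2]$ is at most $2\delta\|F_{3/4}-F_3\|$. Let $\varphi(\xi)$ be a test function supported in $\{|z-\zeta|<r/2\}$. Dividing by $|\eps|$ and letting $\eps\to0$ along the two axes, we get
$$\Big|\int_1^2\big(\D\Lambda(F_s)-F_s(\emptyset)\Theta,\ \varphi\big)\,ds\Big|\le Cr^{-2}\int|\varphi|\,\|F_{3/4}-F_3\|\,d\xi ,$$
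where $C$ does not depend on $N$, $r$ or $r'$.

Now let $N\to\infty$ and then $r'\to0$. Then $F_s(\emptyset)\to1$, and $F_s(\gamma)$ tends to the indicator that $\gamma\cup\Delta(\zeta,sr)$ separates no $w_j$ from infinity. Dominated convergence applies in the second limit, because the indicators are all equal to $1$ on the loops in a fixed neighbourhood of $p$. The limit differs from $F^*$ on a set of mass at most $\sum_j\Pi(\zeta,3r,w_j)$. Hence
$$\big|\big(\D\Lambda(F^*)-\Theta,\ \varphi\big)\big|\le C\int\big(r^{-2}|\varphi|+|\D^t\varphi|\big)\sum_j\Pi(\zeta,3r,w_j)\,d\xi .$$
Any test function $\varphi$ is the integral over $\zeta$ of $\varphi\, r^{-2}\chi((z-\zeta)/r)$, where $\chi$ is a bump function of integral $1$ and small support. By Lemma \ref{pinch}, the resulting bound is $O(r^\eta)$. This proves (\ref{claim}).

The product $G=\prod_j\sigma(w_j)$ is a linear combination of functions of the type $F^*$, with coefficients that add up to $1$. So $\D\Lambda(G)=\Theta$. By the definition of $\Lambda$,
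$$\Lambda(G)=\mu_p(\sigma(z)G=-1)-\tfrac12\log R_\H(p).$$
Replace $\H$ by $\H-iT$ and let $T\to\infty$. The masses converge monotonically. The coefficients that involve mirror images tend to zero, and so does $\D\log R_\H(p)=-1/((p-z)(\bar p-z))$. It remains to put $p=0$, using translation invariance.
\qed

\section{Twist correlation functions}

We now solve these equations. Let $\Omega_n$ be the set of $n$-tuples of distinct points of $\C^*$. As for the boundary equations studied in \cite{FK}, a solution is determined by its limits when points merge.

\begin{lemma}\label{uniq}
Let $n\ge2$, and let $H$ be a real continuous function on $\Omega_n$, invariant under multiplication by $\C^*$, such that $\D_iH=0$ for all $i$. If $H\to0$ whenever two points merge away from the others and from $0$ and $\infty$, then $H=0$.
\end{lemma}

\noindent{\bf Proof.}
The elliptic operator $\sum\bar\D_i\D_i$ annihilates $H$, which is therefore real-analytic. The coefficients of its local expansion in the antiholomorphic variables are holomorphic solutions $f$ of the system. Let ${\cal F}$ be their span.

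By induction on the order, the equations express every derivative of $f$ in terms of the $2^n$ functions $\partial_If=(\prod_{i\in I}\partial_i)f$. These functions thus solve a first-order linear system with holomorphic coefficients on $\Omega_n$. So ${\cal F}$ has finite dimension, and its elements can be continued along all paths. We can write $H=\sum c_{jk}f_j\bar f_k$, with a basis $(f_j)$ of ${\cal F}$ and an invertible matrix $c$. Since $H$ determines ${\cal F}$, this space is stable under monodromy. Its elements are homogeneous of degree $0$.

Consider a generic point of a hyperplane $\{s=0\}$, where $s=z_i-z_j$ or $s=z_i$. The coefficients of our equations have at most simple poles there. The same induction shows that the functions $s^{|I|}\partial_If$ solve a first-order system with at most a simple pole. So $f$ has polynomial growth in $1/|s|$, and ${\cal F}$ is spanned by functions $s^\rho\sum_m(\log s)^mg_m$, where the $g_m$ are holomorphic and do not all vanish on $\{s=0\}$. In the coordinates $s$ and $(z_l)_{l\ne i}$, the operator $\D_i$ is $\frac32\partial_s^2+s^{-1}\partial_s$, plus terms that lower the power of $s$ by at most one. The indicial roots $0$ and $1/3$ are simple and do not differ by an integer. Hence $\rho\in\{0,1/3\}$, and there are no logarithms. We get a decomposition ${\cal F}={\cal F}_0\oplus{\cal F}_{1/3}$, and restriction to $\{s=0\}$ is injective on ${\cal F}_0$.

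Since $H$ is single-valued, $c$ is block-diagonal for this decomposition. The limit of $H$ on $\{s=0\}$ is then given by the first block, which is invertible. For $s=z_i-z_j$, our assumption thus forces ${\cal F}_0=0$.

Take $f\in{\cal F}$ and put $z_i=\zeta_i^3$. As a function of $\zeta$, the quotient $f/\prod_{i<j}(z_i-z_j)^{1/3}$ continues holomorphically through the generic points of all the singular hyperplanes. The remaining singular set has codimension two, so the quotient is single-valued and entire on $\C^n$. As it is homogeneous of negative degree, it vanishes.
\qed
\medbreak

For a set $Z'$ of $2k+1$ points of the sphere, each with charge $1$, let $P_{Z'}$ be the measure $(k!\,\omega^k)^{-1}W\prod d^2y_l$ on $k$ points of charge $-2$. Factors that involve $\infty$ are omitted.

\begin{proposition}\label{twist}
$P_{Z'}$ is a probability measure. Let $Z$ be an even subset of the sphere, let $p$ and $q$ be two further points, and let $m$ be a M\"obius map with $m(p)=0$ and $m(q)=\infty$. The $\mu$-mass of the loops that separate $p$ from $q$ and split $Z$ into two odd parts is
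\begin{equation}\label{plasma}
\int\Big(2\sum_l\log|m(y_l)|-\sum_{z\in Z}\log|m(z)|\Big)\,dP_{Z\cup\{q\}} .
\end{equation}
\end{proposition}

\noindent{\bf Proof.}
By M\"obius invariance, we may take $p=0$ and $q=\infty$. For small $e$, let $I_e(Z)$ be the integral $\la X(Z)\ra_0$ with an additional charge $e$ at the origin. Then (\ref{plasma}) is $V=-\frac32\partial_eI_e|_{e=0}$. Integrating (\ref{bpz}) over the $y_l$, which Lemma \ref{cont} allows, we find $\D_iI_e=\frac{e(e-1)}{6z_i^2}I_e$. Hence
$$\D_iI_0=0,\qquad \D_iV=I_0/(4z_i^2).$$
Both $I_0$ and $V$ are invariant under $\C^*$.

We claim that $I_e(Z)\to I_e(Z\setminus\{z_1,z_2\})$ when $z_1$ and $z_2$ merge, uniformly for small complex $e$. Split $Z$ into two $k$-tuples $z'\ni z_1$ and $z''\ni z_2$. With the Cauchy determinants $C(u,v)=\det(1/(u_i-v_j))$, the integrand for $e=0$ is
$$|C(y,z')C(y,z'')|^{4/3}\,|C(z',z'')|^{-2/3}.$$
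The last factor is asymptotic to $|z_1-z_2|^{2/3}$ times its analogue for $Z\setminus\{z_1,z_2\}$. Expand the first two determinants along the columns of $z_1$ and $z_2$. The terms in which these points are matched with different $y$'s are bounded in $L^{4/3}$, so they disappear in the limit. Each of the other $k$ terms is $(y_l-z_1)^{-1}(y_l-z_2)^{-1}$ times the two smaller determinants. Moreover
$$|z_1-z_2|^{2/3}\,|(y_l-z_1)(y_l-z_2)|^{-4/3}d^2y_l$$
tends to $\omega$ times the Dirac mass at the merging point. These $k$ terms thus concentrate on disjoint regions, and each contributes a factor $\omega$. The weight $\prod|y_l|^{-4e/3}$ does not affect the argument, and the claim follows.

We conclude by induction on $k$, applying Lemma \ref{uniq} first to $I_0-1$ and then, using Proposition \ref{null}, to $B-V$.
\qed

\section{Length correlation functions}

We measure length by counting pairs of nearby points on opposite sides of the loop, in the spirit of \cite{BBM}. For a test function $\rho\ge0$ on $\C^*$ and $s<2/3$, put
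$$k_s^\rho(z,z')=\frac{2/3-s}{2\pi}\,\frac{\rho(z)\chi(z-z')}{|z-z'|^{2+s}},\qquad
\ell_s(\rho)=\iint k_s^\rho\,\big(1-\sigma(z)\sigma(z')\big)\,d^2z\,d^2z'.$$
Here $\chi\ge0$ is a radial cutoff with small support, equal to $1$ near $0$. Its choice is irrelevant as $s\uparrow2/3$.

For a function $C$ of even sets, for $k\ge1$, and with $Z_I=\{z_i,z_i':i\in I\}$, define
$$T_sC=\int\prod_{i=1}^kk_{s_i}^{\rho_i}(z_i,z_i')\sum_{I\subset\{1,\ldots,k\}}(-1)^{k-|I|}C(Z_I).$$
Suppose that $C(Z)=\la{\cal O}X(Z)\ra_a^\beta$, where ${\cal O}$ is $1$, $X(\psi)$ or $\bar X(\psi)$. The integral converges for $\Re s_i<0$, and Lemma \ref{cont} continues it. In (\ref{deg}), a complete pair $\{z_i,z_i'\}$ now contributes $2/3-s_i/2$ to the sum over $S$. When all $\Re s_i\le2/3$, it follows that $\Re\, d(S)>0$ except in two cases. A pair together with one $y$ gives a possible pole at $s_i=0$. A pair alone gives a pole at $s_i=2/3$, which the prefactor cancels.

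Since $\frac{2/3-s}{2\pi}|u|^{2/3-2-s}$ tends to the Dirac mass, the residue merges the pair into a single charge $2$. (This is clear when the other exponents are large, and extends by continuation.) The terms with $I\ne\{1,\ldots,k\}$ are killed by the prefactors. The value of $T_sC$ at $s_1=\cdots=s_k=2/3$ is therefore
$$C^\Phi:=\la{\cal O}\,\Phi(\rho_1)\cdots\Phi(\rho_k)\ra_a^\beta .$$
The same holds for derivatives in $\beta$. It also holds with $C^\Phi=0$ when $C$ is smooth across the diagonals. We call linear combinations of such functions $C$ {\em admissible}.

By Proposition \ref{twist}, all brackets of $X$'s alone are equal to $1$ when $\beta=0$. So for $k\ge1$,
\begin{equation}\label{zero}
\la\Phi(\rho_1)\cdots\Phi(\rho_k)\ra_a=\la X(\psi)\Phi(\rho_1)\cdots\Phi(\rho_k)\ra_a=0 .
\end{equation}

\begin{lemma}\label{dipole}
Let $\mu'$ be a measure on loops such that $C(Z)=\int(\sigma(Z)-1)\,d\mu'$ is admissible, and such that $C(z,z')=O(|z-z'|^{2/3})$ locally in $\C^*$. Then, as all $s_i\uparrow2/3$,
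$$\int\prod_{i=1}^k\big(-\ell_{s_i}(\rho_i)\big)\,d\mu'\longrightarrow C^\Phi .$$
In particular, $\ell_s(\rho)$ converges in $L^k(\mu')$ for every $k\ge2$.
\end{lemma}

\noindent{\bf Proof.}
For $\Re s_i<0$, the integral is $T_sC$. The loops that separate all $k$ pairs have mass $O(\min_i|z_i-z_i'|^{2/3})$. So the integral is holomorphic for $\Re s_i<2/(3k)$, and the poles at $s_i=0$ are absent. Thus $T_sC$ is holomorphic for $\Re s_i<2/3$.

When all the $s_i$ are equal, the integral is (up to the prefactors) the Mellin transform of a positive measure. By Landau's theorem it converges up to its first real singularity, hence for all $s<2/3$. By H\"older's inequality it converges whenever all $\Re s_i<2/3$, and it equals $T_sC$ there. This gives the limit. It follows that $\ell_s(\rho)$ is Cauchy in $L^2$ and bounded in every $L^k$.
\qed
\medbreak

Proposition \ref{twist} with $\{p,q\}=\{0,\infty\}$ shows that for $a=0$ and for $a=1$,
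\begin{equation}\label{Bbeta}
B(Z)=(-1)^a\Big(2\,\partial_\beta\la X(Z)\ra_a^\beta\big|_{\beta=0}-\sum_{z\in Z}\log|z|\Big).
\end{equation}
For two points this is $O(|z-z'|^{2/3})$, because $\log|y/z|$ vanishes at $y=z$. So the lemma applies to $\mu_*$, with $C=-2B$. We call the limit $\ell(\rho)$.

\begin{proposition}\label{mink}
There is a constant $c\in(0,\infty)$ such that $\ell(\rho)=c\int\rho\,dM_\gamma$ for almost every loop.
\end{proposition}

\noindent{\bf Proof.}
Choose $s_n\uparrow2/3$ such that for $\mu_*$-almost every $\gamma$, the measures $\ell_{s_n}$ converge vaguely to a measure $\ell$, which is carried by $\gamma$. The kernels concentrate on the diagonal. So if this convergence holds for $\gamma$, and if $f$ is conformal near $\gamma$, then it holds for $f(\gamma)$, and $\ell$ transforms with the factor $|f'|^{4/3}$. By M\"obius invariance, $\ell$ is thus defined for $\mu$-almost every loop. It is then also defined for the two-sided whole-plane curve $\eta$ through $0$ and $\infty$, which we parametrize by its content.

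The non-decreasing process $H(t)=\ell(\eta(0,t])$ has stationary increments and is self-similar with index $1$. Such a process is linear \cite{V}. Indeed, by the ergodic theorem, $H(n)/n$ tends to the conditional expectation of $H(1)$ given the invariant $\sigma$-field. This conditional expectation therefore has the same law as $H(1)$, and by strict convexity of $e^{-x}$ the two are equal. So $H(n)=nH(1)$. Scaling and monotonicity give $H(t)=tH(1)$.

It follows that $\ell=c(\gamma)M_\gamma$ for $\mu$-almost every $\gamma$. The factor $c(\gamma)$ is conformally invariant. For each $x$, the restriction of $\mu$ to $\{c(\gamma)\le x\}$ thus satisfies conformal restriction, and is a multiple of $\mu$. So $c$ is constant. It is not zero, by (\ref{root}) below.
\qed

\begin{proposition}\label{moments}
Write $\Phi^{(k)}=\Phi(\rho_1)\cdots\Phi(\rho_k)$ and $\ell^{(k)}=\prod_{i=1}^k(-\ell(\rho_i))$. For $k\ge1$ and $\psi\ge0$,
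\begin{align}
\int\ell^{(k)}d\mu_*&=-4(-1)^a\,\partial_\beta\la\Phi^{(k)}\ra_a^\beta\big|_{\beta=0},\label{m1}\\
\int\ell(\psi)\,\ell^{(k)}d\mu&=-\frac{36\pi}\omega\la\bar X(\psi)\Phi^{(k)}\ra_0,\label{m2}\\
\int\ell(\psi)\,\ell^{(k)}d\mu_*&=\frac{18\pi}\omega\Big(\la\bar X(\psi)\Phi^{(k)}\ra_1-\la\bar X(\psi)\Phi^{(k)}\ra_0\Big).\label{m3}
\end{align}
The last identity also holds for $k=0$.
\end{proposition}

\noindent{\bf Proof.}
The first identity follows from (\ref{Bbeta}) and Lemma \ref{dipole}.

Let $Z\subset\C^*$ be even, and put $Z_0=Z$ and $Z_1=Z\cup\{0,\infty\}$. Apply (\ref{plasma}) to $Z_a$ with $m(u)=(u-p)/(u-q)$, and average over $p$ on a small circle of radius $\delta$ around $q$. The integrand becomes $2\sum_l\log^+(\delta/|y_l-q|)$. Near $q$, the one-point density of the $y$'s is
$$\omega^{-1}|y-q|^{-4/3}\big(\la\bar X(q)X(Z)\ra_a+o(1)\big).$$
Since $\int|u|^{-4/3}\log^+(\delta/|u|)\,d^2u=\frac{9\pi}2\delta^{2/3}$, the average is asymptotic to $\frac{9\pi}\omega\delta^{2/3}\la\bar X(q)X(Z)\ra_a$. We integrate against $2k_s^\psi(q,p)$ and let $s\uparrow2/3$. This gives
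\begin{equation}\label{root}
\int\ell(\psi)\,\frac{1-\sigma(Z_a)}2\,d\mu=\frac{18\pi}\omega\la\bar X(\psi)X(Z)\ra_a
\end{equation}
when $\psi$ vanishes near $Z$. The passage to the limit is justified because the loops concerned separate two points of $Z_a$, so that the $L^2(\mu_*)$ bound applies after a M\"obius map. As measures acting on $\psi$, neither side charges $Z$, so (\ref{root}) holds for all $\psi$.

The difference between the cases $a=1$ and $a=0$ of (\ref{root}) computes $\int\ell(\psi)\sigma(Z)\,d\mu_*$. Also,
$$\la\bar X(w)X(z)X(z')\ra_0=|z-z'|^{2/3}\,|(w-z)(w-z')|^{-2/3}.$$
So Lemma \ref{dipole} applies to $\ell(\psi)\mu$ and to the finite measure $\ell(\psi)\mu_*$. This gives (\ref{m3}), and (\ref{m2}) for $k\ge2$.

For $k=1$, we must also control the small loops. The lemma bounds $\int\ell(\psi)\ell_s(\rho)\,d\mu$ as $s\uparrow2/3$. By scale and translation invariance, the loops with diameter of order $2^{-n}$ then contribute $O(2^{2n}\,2^{-4n/3}\,2^{-(2-s)n})=O(2^{-2n/3})$. The loops of larger diameter have finite mass under $\ell(\psi)\mu$, so convergence in $L^2$ suffices for them.
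\qed

\section{The cylinder and Painlev\'e III}

We can now prove our main result.

\begin{proposition}\label{main}
The length $\int|z|^{-4/3}dM_\gamma(z)$ of a loop on the cylinder has a finite mean under $\Prob$. Let $L$ be this length divided by its mean. Equation (\ref{P3}) has a unique solution $U$ on $(0,\infty)$ that tends to $0$ at infinity and is such that $U+\frac13\log r$ is bounded near $0$. For all $r>0$, with $\lambda=9r^{4/3}/(4g^2)$,
$$\E[e^{-\lambda L}]=-3rU'(r),\qquad
\int L\,(1-e^{-\lambda L})\,d\nu=\frac{9r^2}{8\lambda}\cosh2U(r)-1 .$$
\end{proposition}

These are the predictions (2.12) and (2.23) of \cite{Za}, where the scaling functions are $-1/(3r)$ times the Laplace transforms. For contractible loops, the transform diverges because of the small loops. The left-hand side above is its derivative in $\lambda$, with the divergent constant removed.

Until the last step, we use the normalization $L=\int|z|^{-4/3}d\ell$. Series in $\lambda$ are formal. For each coefficient, the parameters $\alpha$ and $\beta$ below are taken in a sufficiently small neighbourhood of $0$.

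\subsection{The two ends of the cylinder}

We would like to integrate both the charges $2$ and the charges $-2$ over the whole cylinder. The result depends on the order of integration, and we first compute how.

Let $\theta\ge0$ be a smooth even function supported in $(-1,1)$, whose integer translates add up to $1$. Put $\theta_n(u)=\theta(\log|u|-n)$ and $\psi(w)=\theta_0(w)|w|^{-4/3}$. A {\em particle} has a type, $x$ (charge $2$) or $y$ (charge $-2$), and a height $n\in\Z+\frac12$. Its test function is
$$\theta_n(x)|x|^{-4/3\pm\alpha}\qquad\hbox{or}\qquad\theta_n(y)|y|^{\pm\beta}.$$
Fix the charge $a\in\{0,1\}$ at the origin. For a finite set $S$ of labelled particles, we define two numbers.
\begin{itemize}
\item $m(S)$ is the value of the distribution $W$ on these test functions, with a further charge $-1$ at a point $w$ that is tested against $\psi$. The sign is $+$ for $n<0$ and $-$ for $n>0$. We put $m(S)=0$ unless $\#y=\#x+a-1$.
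\item $v(S)$ is the same quantity without $w$, and with the sign $+$ at all heights. We put $v(S)=0$ unless $\#y=\#x$, and $v(\emptyset)=1$.
\end{itemize}
The generating series of $m$ is
$$F_a(\alpha,\beta)=\sum_{j,k}\frac{\lambda^j}{j!\,k!\,\omega^k}\sum_{S}m(S),$$
where the inner sum is over the heights of $j$ particles of type $x$ and $k$ of type $y$. Define also
$$J(\lambda)=\sum_{j\ge1}\frac{(-1)^{j+1}\E[L^j]}{j\cdot j!}\lambda^j,\qquad\hbox{so that}\quad\lambda J'=1-\E[e^{-\lambda L}].$$

\begin{lemma}\label{ends}
The moments $\E[L^j]$ are finite. The sums that define $F_a$ converge absolutely when $\alpha,\beta\ge0$ and $\alpha+\beta>0$. The following limits exist, and
$$\lim_{\beta\downarrow0}F_a(0,\beta)=e^{(-1)^aJ/2}\,\lim_{\alpha\downarrow0}F_a(\alpha,0).$$
\end{lemma}

\noindent{\bf Proof.}
This is a linked-cluster argument. Take first $\alpha=\beta=0$. With respect to the measures $d^2u/|u|^2$, the density against which the functions $\theta_n$ are tested is $W\prod_{u\ne0}|u|^{c(e_u)}$, where $c(e)=e(e-1)/3$.

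Give $w$ the height $0$, and cut the points into clusters at the gaps of length at least $3$ between consecutive heights. If $u$ is in a lower cluster than $u'$, write $|u-u'|=|u'|\,|1-u/u'|$. The density becomes a tensor product over the clusters, multiplied by the smooth factors $|1-u/u'|^{2e_ue_{u'}/3}$. Across a gap of length $d$, these factors are $1+O(e^{-d})$, together with their derivatives. In the tensor product, each cluster sees the total charge $Q$ below it (including $a$) as a charge at the origin. If the cluster changes this total to $Q'$, its factor is homogeneous of degree $c(Q')-c(Q)$. For given $|S|$, there are finitely many clusters up to translation. Summing by parts, we see that $m(S)$ and $v(S)$ are bounded by a constant times the product over the gaps of $e^{-c(Q)d}$.

Now $c(0)=c(1)=0$, and $c(Q)\ge2/3$ for all other integers $Q$. Below $w$, one has $Q\in a+2\Z$. So a gap there is penalized unless the particles below it are neutral. Hence, if $S'$ is the part of $S$ below a gap of length $d$ (which for $m$ lies below $w$),
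\begin{equation}\label{fact}
\begin{aligned}
m(S)&=v(S')\,m(S\setminus S')+O(e^{-2d/3}),\\
v(S)&=v(S')\,v(S\setminus S')+O(e^{-2d/3}).
\end{aligned}
\end{equation}
For complex $\alpha$ and $\beta$, all these bounds are multiplied by $e^{C(|\alpha|+|\beta|)N}$, where $N=\max_S|n|$. In $m$, the charge at infinity is also $a$. So $m$ is invariant under the reflection $S\mapsto\check S$ of the heights, which is induced by $u\mapsto1/u$. This gives the corresponding statement for gaps above $w$.

Products of generating series correspond to the convolution $(f*f')(S)=\sum_{T\subset S}f(T)f'(S\setminus T)$. Let $S_-$ and $S_+$ be the particles of negative and positive height, and put
$$v_0(S)=v(S_-)\,v(\check S_+),\qquad \kappa=\log_*v,\qquad m_0=m*v_0^{-1}.$$
If (\ref{fact}) were exact for all subsets of $S$, then $\kappa(S)$ would vanish as soon as a gap splits $S$. Similarly, $m_0(S)$ would vanish as soon as a gap separates a non-empty $S'$ from $w$, since it would contain the factor $(v*v^{-1})(S')$ or its reflection. There is always a gap of length comparable to $N$. So $m_0(S)$ decays exponentially in $N$, and so does $\kappa(S)$ if $S$ contains a particle of height $-\frac12$. In particular, the generating series of $m_0$ is holomorphic near $\alpha=\beta=0$.

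If $S$ has $j$ particles of each type, lowering all its heights by one multiplies $\kappa(S)$ by $e^{-j(\alpha+\beta)}$. Summing these geometric series at both ends, we obtain the absolute convergence, and
\begin{equation}\label{cluster}
F_a(\alpha,\beta)=H(\alpha,\beta)\exp\Big(2\sum_{j\ge1}\frac{\lambda^jK_j(\alpha,\beta)}{1-e^{-j(\alpha+\beta)}}\Big)
\end{equation}
with $H$ and $K_j$ holomorphic near $0$. Here $K_j$ is $(j!^2\omega^j)^{-1}$ times the sum of $\kappa(S)$ over the configurations whose highest particle has height $-\frac12$. We may require instead that the highest particle {\em of type $x$} has height $-\frac12$. This multiplies each term by an integer power of $e^{j(\alpha+\beta)}$, and therefore only changes $H$ by a holomorphic factor.

With this choice, the heights of the $y$'s are unrestricted. Summing over them turns the $v$'s into brackets $\la\Phi\cdots\Phi\ra_a^\beta$, and $\kappa$ into the cumulant of these brackets. They all vanish at $\beta=0$, by (\ref{zero}). So $K_j(\alpha,0)=0$, and to first order in $\beta$ the cumulant is the bracket itself. By (\ref{m1}),
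$$\partial_\beta K_j(0,0)=\frac{(-1)^{a+j+1}}{4\,j!}\sum_{\max n_i=-1/2}\int\prod_{i=1}^j\ell\big(\theta_{n_i}|x|^{-4/3}\big)\,d\mu_* .$$
The sum is over all $(n_1,\ldots,n_j)$ modulo translations. Since $\mu_*=d\tau\otimes\Prob$, it is equal to $\E[L^j]$, which is thus finite. The exponential in (\ref{cluster}) is therefore $1$ when $\beta=0$, and it tends to $e^{(-1)^aJ/2}$ when $\alpha=0$ and $\beta\downarrow0$.
\qed

\subsection{Charge conjugation}

\noindent{\bf Proof of Proposition \ref{main}.}
We evaluate the two limits of Lemma \ref{ends} separately.

When $\beta=0$, we sum first over the heights of the $y$'s. This produces the brackets of Proposition \ref{moments}. The test functions of the $x$'s add up to $|x|^{-4/3}e^{-\alpha|\log|x||}$, up to a factor between $1$ and $e^\alpha$. Write $A_a=\lim_{\alpha\downarrow0}F_a(\alpha,0)$. By monotone convergence in each coefficient, and since $\int\theta=1$,
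\begin{equation}\label{polymer}
\frac{18\pi}\omega(A_1-A_0)=\E[Le^{-\lambda L}],\qquad
\frac{36\pi}\omega A_0=\int L(1-e^{-\lambda L})\,d(\Prob+\nu).
\end{equation}

When $\alpha=0$, we sum first over the heights of the $x$'s. The interaction between $w$, the $x$'s and the $y$'s does not change if we reverse the signs of their charges. The remaining factors are the interactions with the origin and the weights $|w|^{-4/3}$ and $|x|^{-4/3}$. Their product can be written as
$$|w|^{-2}\prod|y|^{-4/3}\ \times\ \Big(|w|^{2/3}\prod|x|^{-4/3}\prod|y|^{4/3}\Big)^{1-a}.$$
The last factor is the interaction of the reversed charges with a charge $1-a$ at the origin. So the integral over the $j$ points $x$ is $j!\,\omega^j\la X(w)\prod\Phi(y)\ra_{1-a}$. By (\ref{zero}), this bracket vanishes unless there is no $y$, in which case it is $1$ and $j=1-a$. Since $\int\theta_0(w)|w|^{-2}d^2w=2\pi$, we get
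$$F_1(0,\beta)=2\pi,\qquad F_0(0,\beta)=2\pi\omega\lambda .$$

Lemma \ref{ends} now gives $A_1=2\pi e^{J/2}$ and $A_0=2\pi\omega\lambda e^{-J/2}$. In particular $\E[L]=36\pi^2/\omega$. From now on we divide $L$ by this mean, and we put $b=\omega^2/(36\pi^2)=g^6/36$. Then (\ref{polymer}) becomes
\begin{equation}\label{final}
\begin{aligned}
(\lambda J')'=\E[Le^{-\lambda L}]&=e^{J/2}-b\lambda e^{-J/2},\\
1+\int L(1-e^{-\lambda L})\,d\nu&=e^{J/2}+b\lambda e^{-J/2}.
\end{aligned}
\end{equation}
The first equation has a unique formal solution with $J(0)=0$. This solution converges, since the corresponding integral equation is a contraction on a small disc. So $L$ has exponential moments under $\Prob$ and under $L^2d\nu$. All terms of (\ref{final}) are then analytic in a half-plane $\{\Re\lambda>-c\}$, and the identities hold for all $\lambda\ge0$.

Put $\lambda=9r^{4/3}/(4g^2)$ and
\begin{equation}\label{defU}
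U(r)=-\tfrac13\log r+\log(2/g)+\tfrac14J(\lambda).
\end{equation}
Then $-3rU'=1-\lambda J'=\E[e^{-\lambda L}]$, and
$$\tfrac9{16}r^2e^{2U}=\lambda e^{J/2},\qquad\tfrac9{16}r^2e^{-2U}=b\lambda^2e^{-J/2}.$$
Since $r(rU')'=\frac49\lambda(\lambda J')'$, the first line of (\ref{final}) is (\ref{P3}). The second line is the formula for $\nu$.

It remains to identify $U$. It is positive because $\E[Le^{-\lambda L}]>0$, and decreasing because $\E[e^{-\lambda L}]>0$. As $rU'$ is bounded and $(rU')'=\frac r2\sinh2U$, its limit at infinity is $0$. If $\tilde U$ is another solution with the stated properties, then $|U-\tilde U|$ is a bounded radial subharmonic function on the punctured plane that vanishes at infinity. It is therefore zero.
\qed

\section{Remarks}

\begin{itemize}
\item
The moments of $L$ can be read off from (\ref{final}). For instance, the length of the winding loop satisfies, in any units,
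$$\frac{\E[L^2]}{\E[L]^2}=\frac{\Gamma(1/3)^6}{36\,\Gamma(2/3)^6}-\frac12=1.165\ldots$$

\item
The constant $\log(2/g)$ in (\ref{defU}) came from the elementary integral $\omega$ and from the factor $18\pi$ in (\ref{root}). It agrees with the connection formula of McCoy, Tracy and Wu \cite{MTW} for the solution of (\ref{P3}) that decays at infinity. We did not use that formula, so this is an independent check of the computation.

\item
By \cite{MTW}, $-U'(r)\sim K_1(r)/\pi$ at infinity. De Bruijn's Tauberian theorem then gives the probability that the loop is unusually short:
$$\lim_{x\downarrow0}x^3\log\Prob[L<x]=-g^6/108 .$$

\item
All our statements concern the continuum loop measure. To transfer them to self-avoiding polygons on a lattice, one needs their convergence to $\mu$ together with that of their length, which we do not address. Nor do we compute the constant in Proposition \ref{mink}, which only sets the unit of length.
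\end{itemize}

\begin{thebibliography}{99}
\bibitem{ACSW} M. Ang, G. Cai, X. Sun, B. Wu, SLE loop measure and Liouville quantum gravity, preprint (2024).
\bibitem{BJ} G. Baverez, A. Jego, The CFT of SLE loop measures and the Kontsevich--Suhov conjecture, arXiv:2407.09080.
\bibitem{BV} D. Beliaev, F. Johansson Viklund, Some remarks on SLE bubbles and Schramm's two-point observable, Comm. Math. Phys. 320 (2013).
\bibitem{BBM} J. Bourgain, H. Brezis, P. Mironescu, Another look at Sobolev spaces, in {\em Optimal control and partial differential equations}, IOS Press (2001).
\bibitem{CFIV} S. Cecotti, P. Fendley, K. Intriligator, C. Vafa, A new supersymmetric index, Nucl. Phys. B 386 (1992).
\bibitem{CV} S. Cecotti, C. Vafa, Topological--anti-topological fusion, Nucl. Phys. B 367 (1991).
\bibitem{DF} V. Dotsenko, V. Fateev, Conformal algebra and multipoint correlation functions in 2D statistical models, Nucl. Phys. B 240 (1984).
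\bibitem{DRC} B. Doyon, V. Riva, J. Cardy, Identification of the stress-energy tensor through conformal restriction in SLE and related processes, Comm. Math. Phys. 268 (2006).
\bibitem{FS} P. Fendley, H. Saleur, $N=2$ supersymmetry, Painlev\'e III and exact scaling functions in 2D polymers, Nucl. Phys. B 388 (1992).
\bibitem{FK} S. Flores, P. Kleban, A solution space for a system of null-state partial differential equations, Parts 1 and 2, Comm. Math. Phys. 333 (2015).
\bibitem{FW} R. Friedrich, W. Werner, Conformal restriction, highest-weight representations and SLE, Comm. Math. Phys. 243 (2003).
\bibitem{FM} W. Fulton, R. MacPherson, A compactification of configuration spaces, Ann. of Math. 139 (1994).
\bibitem{GC} A. Gamsa, J. Cardy, Correlation functions of twist operators applied to single self-avoiding loops, J. Phys. A 39 (2006).
\bibitem{GQW} M. Gordina, W. Qian, Y. Wang, Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra, arXiv:2407.09426.
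\bibitem{HWZ} Y. Han, Y. Wang, M. Zinsmeister, On the Brownian loop measure, J. Stat. Phys. 175 (2019), arXiv:1707.00965.
\bibitem{JSW} S. Jin, X. Sun, B. Wu, Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT, arXiv:2611.27767.
\bibitem{LR} G. Lawler, M. Rezaei, Minkowski content and natural parameterization for the Schramm--Loewner evolution, Ann. Probab. 43 (2015).
\bibitem{LSW} G. Lawler, O. Schramm, W. Werner, On the scaling limit of planar self-avoiding walk, Proc. Sympos. Pure Math. 72 (2004).
\bibitem{LW} G. Lawler, W. Werner, The Brownian loop soup, Probab. Theory Related Fields 128 (2004).
\bibitem{MTW} B. McCoy, C. Tracy, T.T. Wu, Painlev\'e functions of the third kind, J. Math. Phys. 18 (1977).
\bibitem{NW} \c S. Nacu, W. Werner, Random soups, carpets and fractal dimensions, J. London Math. Soc. 83 (2011).
\bibitem{RZ} M. Rezaei, D. Zhan, Higher moments of the natural parameterization for SLE curves, Ann. Inst. H. Poincar\'e Probab. Statist. 53 (2017).
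\bibitem{Sa} H. Saleur, Polymers and percolation in two dimensions and twisted $N=2$ supersymmetry, Nucl. Phys. B 382 (1992).
\bibitem{Sch} M. Schiffer, Hadamard's formula and variation of domain-functions, Amer. J. Math. 68 (1946).
\bibitem{SC} J. Simmons, J. Cardy, Twist operator correlation functions in $O(n)$ loop models, J. Phys. A 42 (2009).
\bibitem{V} W. Vervaat, Sample path properties of self-similar processes with stationary increments, Ann. Probab. 13 (1985).
\bibitem{W} W. Werner, The conformally invariant measure on self-avoiding loops, J. Amer. Math. Soc. 21 (2008).
\bibitem{Za} Al.B. Zamolodchikov, Painlev\'e III and 2D polymers, Nucl. Phys. B 432 (1994), arXiv:hep-th/9409108.
\bibitem{Z1} D. Zhan, SLE loop measures, Probab. Theory Related Fields 179 (2021), arXiv:1702.08026.
\bibitem{Z2} D. Zhan, Exponential integrability of SLE Minkowski content, arXiv:2611.34878.
\end{thebibliography}
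\end{document}
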